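\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exam}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{O_\prec}
\newcommand{\bX}{\bar X}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\title[Unbinding of two driven probes]{Unbinding and critical fluctuations of two driven probes in the symmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two probes, pulled in opposite directions by constant forces, in the symmetric simple exclusion process on $\Z$ at density $\rho$. B\'enichou, D\'emery and Poncet predicted an unbinding transition, at which the probes separate like $t^{1/4}$. We prove this for all values of the two forces. There is an explicit density $\rho_c$ such that the distance between the probes is of order $t^{1/2}$ if $\rho<\rho_c$, of order $t^{1/4}$ if $\rho=\rho_c$, and $o(t^{1/4})$ if $\rho>\rho_c$.

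At $\rho_c$ we also identify the scaling limit of the distance. It is not Gaussian. It is the unique solution of a system of singular Volterra equations, in which the distance is coupled to a pressure by an ideal gas law: their product is the number of particles trapped between the probes. When no particle is trapped, this law is a Skorokhod reflection.
\end{abstract}

\subjclass[2020]{60K35, 60F17}
\keywords{exclusion process, driven tracer, single file, unbinding, reflection, Volterra equation}
\maketitle

\section{Introduction}
This article concerns the distance between two driven particles in a single file. In the nearest-neighbor symmetric exclusion process on $\Z$, particles keep their order, and the crowd on either side of two tagged `probes' presses them together. If the probes are pulled apart, the forces compete with this pressure. We ask what happens when the two exactly balance.

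Much is known about a single probe. Without a force, its fluctuations are of order $t^{1/4}$ \cite{A} and converge to a fractional Brownian motion \cite{PS}. With a force, it moves by a multiple of $\sqrt t$. This was predicted in \cite{BOMR} and proved by Landim, Olla and Volchan \cite{LOV}. Fluctuations in equilibrium are treated in \cite{LV}, and non-rigorous results out of equilibrium can be found in \cite{DM}, \cite{GRIB}, \cite{GB}. Finite systems with particle-dependent rates split into stable clouds \cite{MMPW}. For a nearly close-packed semi-infinite system with one driven end particle, the displacement of this particle is $t^{1/2+o(1)}$ \cite{MPW}.

For two probes, B\'enichou, D\'emery and Poncet \cite{BDP} predicted an `unbinding' transition, using non-rigorous hydrodynamic arguments and simulations. Weak forces leave the probes together, strong forces separate them like $t^{1/2}$, and at the transition they separate like $t^{1/4}$. To our knowledge, the critical exponent has not been proved, and no limit law has been proposed.

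The spacings between particles form a zero-range process \cite{K}, in which the space between the probes consists of slow sites. For bounded zero-range rates, Sethuraman and Xue \cite{SX} proved that a slow site stores macroscopic mass only while the adjacent density sits at a threshold. Our question is posed exactly at such a threshold, where the hydrodynamic scale shows no stored mass. We mention also that interfaces above a wall have reflected stochastic heat equations \cite{NP} as fluctuation limits \cite{FO}, \cite{FL}, and that reflection at one point is studied by Dirichlet forms in \cite{GR}. The limits in \cite{FO}, \cite{FL} are taken in equilibrium. Here, unless the forces are equal, the probes travel together like $\sqrt t$ through a bath which is out of equilibrium.

\subsection{Sketch of results}
Theorem \ref{thm:phases} locates the transition and bounds the distance in each phase. Theorem \ref{thm:limit}, our main result, gives the critical scaling limit $\gamma$. Suppose that $n-1$ bath particles lie between the probes. When the forces are equal, $\gamma$ is determined by
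\begin{equation}\label{eq:intro}
\gamma(t)=2\sqrt m\,B(t)+m\int_0^t\frac{\alpha(ds)}{\sqrt{t-s}}\ \ge0,
\qquad \gamma(t)\,\alpha(dt)=(n-1)\,dt .
\end{equation}
Here $B$ is a standard fractional Brownian motion of index $1/4$, $m=2(1-\rho)/(\rho\sqrt\pi)$, and $\alpha$ is a nonnegative measure, the pressure between the probes. For $n=1$, the second relation is a reflection. For $n\ge2$, it is a repulsion of Bessel type, so that even one trapped particle is visible in the limit. Unequal forces lead to a similar system with time-inhomogeneous kernels.

\subsection{Proof ideas}
With suitable weights, the counting function of the particles beyond a probe solves a linear heat equation, with a sink at the probe and a martingale noise. An analogous equation is used for the Atlas model in \cite{DT}. The counting function vanishes behind the probe, and linearizing this fact gives a Volterra equation.

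This equation only controls time averages of the position. To remove the average, we use the basic coupling to bound increments in one direction. The gas law comes from a virial identity for the trapped particles. For uniqueness, we use the sign which the gas law gives to the product of two differences, as in the energy arguments of \cite{JLT}, \cite{SX}. The positivity that this requires comes from an Ornstein--Uhlenbeck resolvent.

\subsection{Paper outline}
Sections \ref{sec:model} and \ref{sec:results} contain the model and the results. In Section \ref{sec:outline}, we derive the heat equation and prove the theorems from the estimates which follow. These are the coupling bounds (Section \ref{sec:coupling}), the linearization (Section \ref{sec:linear}), the gas law (Section \ref{sec:gas}), the study of limit points (Section \ref{sec:tight}), the convergence of the noise (Section \ref{sec:noise}), and uniqueness (Section \ref{sec:unique}).

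\section{Model description}\label{sec:model}
Fix $n\ge1$, $\rho\in(0,1)$, $c_\pm>1$ and $r_\pm>0$. Particles occupy sites $\cdots<z_0(t)<z_1(t)<\cdots$ of $\Z$. Each has a Poisson clock for each direction, and jumps onto occupied sites are suppressed. The probes are the particles $0$ and $n$. Particle $n$ attempts jumps to the right at rate $c_+r_+$ and to the left at rate $r_+$. Particle $0$ attempts jumps to the left at rate $c_-r_-$ and to the right at rate $r_-$. Thus the outward forces are $\log c_\pm$. All other clocks have rate $1$.

The positions $z_0(0),\dots,z_n(0)$ are fixed. Initially, the sites outside $[z_0(0),z_n(0)]$ are occupied independently with probability $\rho$. We put
\[
X_+=z_n,\qquad X_-=-z_0,\qquad G=X_++X_--n ,
\]
so that $G$ is the number of empty sites between the probes.

\subsection{Half systems}
The right half consists of the particles $i\ge n$. The left half is the mirror image of the particles $i\le0$. The halves feel the rest of the system only through
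\[
a_+=\one\{z_n-z_{n-1}=1\},\qquad a_-=\one\{z_1-z_0=1\}.
\]
Statements without the subscript $\pm$ apply to either half, and are written for the right one.

Let $\zeta_j=z_{n+j}-z_{n+j-1}-1$, $j\ge1$, be the gaps. A nonempty gap sends a hole to each neighboring gap at rate $1$. In addition, holes leave through gap $1$ at rate $cr\one\{\zeta_1\ge1\}$, and enter it at rate $r(1-a)$.

The {\it free half} is obtained by deleting the particles $i<n$, so that $a\equiv0$. It uses the same clocks and initial positions, and is marked by a superscript $0$. Common clocks preserve the order of gaps. Hence $\zeta\le\zeta^0$, and
\begin{equation}\label{eq:D}
D:=X-X^0=\sum_{j\ge1}(\zeta^0_j-\zeta_j)\ge0,\qquad G=G^0+D_++D_-,
\end{equation}
where $G^0=X^0_++X^0_--n$.

\subsection{Self-similar profiles}
Let $p_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$ and $\Phi_t(x)=\int_{-\infty}^xp_t$. The function
\[
\psi(A)=\int_0^\infty\frac y2\,e^{-Ay/2-y^2/4}\,dy=1-\frac{A\,\Phi_1(-A)}{2p_1(A)}
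\]
decreases from $\infty$ to $0$, and $\psi(0)=1$. Define
\[
b_\pm=c_\pm-1,\qquad \kappa_\pm=2/b_\pm,\qquad \rho^*_\pm=b_\pm/c_\pm,\qquad A_\pm=\psi^{-1}(\rho/\rho_\pm^*).
\]
The sum $A_++A_-$ is continuous and strictly decreasing in $\rho$. It vanishes at a unique density $\rho_c$, which lies between $\rho^*_-$ and $\rho^*_+$.

For one half, put $\bX(t)=A\sqrt t$ and
\[
\varrho(x,t)=\rho+(\rho^*-\rho)\frac{\Phi_t(-x)}{\Phi_1(-A)},\qquad
\bar H(x,t)=c\int_{-\infty}^x\varrho(y,t)\one\{y>\bX(t)\}\,dy .
\]
The equation for $A$ is the Stefan condition $\rho^*\bX'=-\partial_x\varrho$ at $x=\bX$. Consequently $(\partial_t-\partial_x^2)\bar H=-b\delta_{\bX(t)}$, and
\begin{equation}\label{eq:Hbar}
\bar H(x,t)=c\rho\int_0^\infty p_t(x-y)\,y\,dy-b\int_0^tp_{t-s}(x-\bX(s))\,ds .
\end{equation}

\subsection{Conventions}
We write $Z\prec Z'$ if for each $\e>0$ there is almost surely a finite $C$ such that $Z\le Ct^\e Z'$ for all $t\ge2$. The bound is understood to be uniform over the other time variables in $[0,2t]$, and over sites and labels in $[-t^2,t^2]$. It is an upper bound only. We write $Z=\Op(Z')$ if $|Z|\prec Z'$.

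If all moments of $Z/Z'$ are bounded uniformly over integer arguments, then $Z=\Op(Z')$ at such arguments, by the Borel--Cantelli lemma. Other times are reached by noting that a counting process of bounded rate makes $\Op(1)$ jumps per unit time. We use this without comment for sums of independent variables and for martingales with bounded jumps.

\section{Results}\label{sec:results}
\begin{Thm}\label{thm:phases}
Almost surely, the following hold for every $\e>0$ as $t\to\infty$.
\begin{enumerate}
\item If $\rho<\rho_c$, then $X_\pm(t)=A_\pm\sqrt t+O(t^{1/4+\e})$, and $G(t)/\sqrt t\to A_++A_->0$.
\item If $\rho=\rho_c$, then $X_\pm(t)=A_\pm\sqrt t+O(t^{1/4+\e})$, and $G(t)=O(t^{1/4+\e})$.
\item If $\rho>\rho_c$, then $G(t)=O(t^{1/5+\e})$.
\end{enumerate}
\end{Thm}

To describe the critical limit, take independent Brownian motions $B_\pm$ and space-time white noises $W_\pm$. For each half, define the Gaussian process
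\begin{equation}\label{eq:Y}
\begin{split}
Y(t)=\frac2{\rho^*}\Big[&\sqrt{\rho(1-\rho)}\int_0^\infty\Phi_t(\bX(t)-y)\,dB(y)\\
&+\int_0^t\!\int_{\bX(s)}^\infty p_{t-s}(\bX(t)-y)\sqrt{2\varrho(1-\varrho)(y,s)}\;W(dy\,ds)\Big].
\end{split}
\end{equation}
For $0\le s<t$, let
\[
k(t,s)=p_{t-s}(A\sqrt t-A\sqrt s),\qquad K(t,s)=\frac{A}{\sqrt t+\sqrt s}\,k(t,s).
\]
We write $k\alpha(t)=\int_{[0,t)}k(t,s)\alpha(ds)$ and $Kf(t)=\int_0^tK(t,s)f(s)ds$. At $\rho_c$, we let $A=A_+=-A_-$ in these kernels. The kernels of the left half are then $k$ and $-K$.

\begin{Def}\label{def:sol}
Let $Y_\pm$ be continuous and $O(t^{1/5})$ as $t\downarrow0$. A {\it solution} driven by $Y_\pm$ consists of continuous functions $\xi_\pm$ on $[0,\infty)$, which are $O(t^{1/5})$ as $t\downarrow 0$, and a nonnegative Radon measure $\alpha$ on $[0,\infty)$, such that
\begin{gather}
\xi_\pm=Y_\pm\pm K\xi_\pm+\kappa_\pm k\alpha\quad\text{for a.e. }t,\label{eq:volterra}\\
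\gamma:=\xi_++\xi_-\ge0,\qquad \gamma(t)\,\alpha(dt)=(n-1)\,dt.\label{eq:gas}
\end{gather}
\end{Def}

\begin{Thm}\label{thm:limit}
Let $\rho=\rho_c$. Almost surely, there is exactly one solution driven by the processes \eqref{eq:Y}. As $N\to\infty$,
\[
\big(N^{-1/2}G(N^2t)\big)_{t\ge0}\ \Longrightarrow\ (\gamma(t))_{t\ge0}
\]
in the locally uniform topology. In particular, $t^{-1/4}G(t)\Rightarrow\gamma(1)$. The variable $\gamma(1)$ is nonnegative and unbounded, and hence not Gaussian. If $n\ge2$, it is almost surely positive.
\end{Thm}

\begin{Exam}[Equal forces]
If $c_\pm=c$, then $\rho_c=1-1/c$. At this density $A=0$ and $K=0$, and \eqref{eq:Y} gives
\[
\operatorname{Cov}(Y_\pm(t),Y_\pm(s))=\frac{2(1-\rho)}{\rho\sqrt\pi}\big(\sqrt t+\sqrt s-\sqrt{|t-s|}\big).
\]
Adding the two equations \eqref{eq:volterra} yields \eqref{eq:intro}. Since $\alpha(dt)\ge(n-1)\gamma^{-1}dt$ when $n\ge2$, scaling and Jensen's inequality give $(\mathbb E\gamma(1))^2\ge2m(n-1)$.
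\end{Exam}

\begin{Rmk}
The exponent $1/5$ in the bound phase is not expected to be sharp, since \cite{BDP} predicts a finite distance. For equal forces, $G(t)$ is indeed tight. In that case the gaps have an invariant product geometric law, with parameter $1-\rho$ outside the probes and $c(1-\rho)<1$ between them, and our initial law has a bounded density with respect to it. We do not prove tightness for unequal forces.
\end{Rmk}

\section{Proof outline}\label{sec:outline}
\subsection{Stochastic differentials}
Fix a half, free or not. Give the probe the weight $w_n=1/r$ and the other particles the weight $w_i=c$. Up to the rates, these are the reciprocals of the traffic solutions in \cite{MPW}. Let
\[
H(x,t)=\sum_{i\ge n}w_i\one\{z_i(t)\le x\}.
\]
Let $P_t=e^{t\Delta}$ be the lattice heat semigroup, with kernel $q_t$. Let $m_y$ be the compensated weighted current from $y$ to $y+1$. For integer $x$ and $u\le t$, put
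\begin{gather*}
M_u(x,t)=-\sum_y\int_u^tq_{t-s}(x-y)\,dm_y(s),\\
E(x,t)=P_tH(\cdot,0)(x)-c\rho\int_0^\infty p_t(x-y)\,y\,dy+M_0(x,t).
\end{gather*}
We extend $E$ from integer $(x,t)$ by bilinear interpolation, and define
\[
\xi(t)=X(t)-\bX(t),\qquad \hat Y(t)=-\kappa E(\bX(t),t).
\]

\begin{Lem}\label{lem:duhamel}
For integer $x$ and $u\le t$,
\begin{equation}\label{eq:duhamel}
H(x,t)=P_{t-u}H(\cdot,u)(x)+M_u(x,t)-\int_u^t(b+a(s))\,p_{t-s}(x-X(s))\,ds+O(\log(2+t)).
\end{equation}
For real $x$ and $t$,
\begin{equation}\label{eq:main}
\begin{split}
(H-\bar H)(x,t)={}&E(x,t)-b\int_0^t\big[p_{t-s}(x-X(s))-p_{t-s}(x-\bX(s))\big]ds\\
&-\int_0^ta(s)\,p_{t-s}(x-X(s))\,ds+\Op(1).
\end{split}
\end{equation}
Moreover, $E(0,0)=O(1)$, and for every $p\ge2$,
\begin{equation}\label{eq:moments}
\|M_u(x,t)\|_p\le C_p(1+t-u)^{1/4},\qquad
\|E(x,t)-E(x',t')\|_p\le C_p\big(|x-x'|^{1/2}+|t-t'|^{1/4}\big).
\end{equation}
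\end{Lem}

\begin{proof}
Write $\nabla^+f(y)=f(y+1)-f(y)=\nabla^-f(y+1)$. For each pair of consecutive particles, the weight times the rate of jumping toward the other equals $c$. So the two terms suppressed by the exclusion rule cancel, and the drift of $\sum_{i\ge n}w_if(z_i)$ is
\[
c\sum_{i>n}\Delta f(z_i)+c\nabla^+f(X)-(1-a)\nabla^-f(X)
=\sum_{i\ge n}w_i\Delta f(z_i)+(b+a)\nabla^-f(X)+(c-w_n)\Delta f(X).
\]
Apply this with $f_s(y)=\sum_{y'\ge y}q_{t-s}(y'-x)$, which solves $\partial_sf+\Delta f=0$. The bounds $|\nabla^\pm q_\tau|\le C/\tau$ and $|q_\tau-p_\tau|\le C\tau^{-3/2}$ for $\tau\ge1$ give \eqref{eq:duhamel}. Subtracting \eqref{eq:Hbar} gives \eqref{eq:main} at integer points. Each term of \eqref{eq:main} changes by $\Op(1)$ across a unit square.

The martingales $m_y$ have bounded jumps, bounded rates and no common jumps. Also
\[
\int_0^\infty\sum_y\big(q_{t-s}(x-y)-q_{t'-s}(x'-y)\big)^2ds\le C\big(|x-x'|+|t-t'|^{1/2}\big),
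\]
where $q_\tau=0$ for $\tau<0$, and $\int_0^\tau\sum_yq_s(y)^2ds\le C\sqrt\tau$. Burkholder's inequality therefore bounds the martingale terms in \eqref{eq:moments}. Up to $O(1)$, the function $H(x,0)-c\rho\max(x,0)$ vanishes for $x\le0$ and is a centered random walk for $x\ge0$. Replacing $P_t$ by $p_t$ on a Lipschitz function costs $O(1)$. This bounds the initial term.
\end{proof}

\subsection{Proof of Theorem \ref{thm:phases}}
By Proposition \ref{prop:free}, the free halves satisfy
\begin{equation}\label{eq:freebounds}
|\xi^0(t)|\prec t^{1/4},\qquad |\xi^0(s)-\xi^0(u)|\prec|s-u|^{1/4}+t^{1/5}.
\end{equation}
By Lemma \ref{lem:trapped}, if $G\ge g\ge1$ on $(u,s)$, then
\begin{equation}\label{eq:Dup}
D_\pm(s)-D_\pm(u)\prec1+\sqrt{s-u}\,/g .
\end{equation}

If $\rho<\rho_c$, then $G(t)\ge G^0(t)\ge\delta\sqrt t$ eventually, for some $\delta>0$. So $D_\pm(t)-D_\pm(t/2)\prec1$. Summing over dyadic scales gives $D_\pm(t)\prec1$, which proves (1).

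For the other cases, let $s'\le s$ and $g\ge1$. Let $u$ be the supremum of the times in $[s',s]$ at which $G<g$, with $u=s'$ if there are none. Then \eqref{eq:D} and \eqref{eq:Dup} give
\begin{equation}\label{eq:excursion}
G(s)\le\max\{G(s'),g+1\}+G^0(s)-G^0(u)+\Op\big(1+\sqrt{s-u}\,/g\big).
\end{equation}
If $\rho=\rho_c$, then $G^0=\xi^0_++\xi^0_--n$. The choice $g=(1+s-s')^{1/4}$ yields
\begin{equation}\label{eq:onesided}
G(s)-G(s')\prec(s-s')^{1/4}+t^{1/5}.
\end{equation}
Taking $s'=0$, we get $G(t)\prec t^{1/4}$. By \eqref{eq:D}, also $D_\pm(t)\prec t^{1/4}$, which proves (2).

If $\rho>\rho_c$, let $\delta=-(A_++A_-)>0$ and $\tau=t-u$. Take $s'=0$, $s=t$ and $g=t^{1/5}$ in \eqref{eq:excursion}. Then
\[
G(t)\le-\frac{\delta\tau}{2\sqrt t}+\Op\big(t^{1/5}+\tau^{1/4}+\tau^{1/2}t^{-1/5}\big).
\]
Maximizing over $\tau$ gives $G(t)\prec t^{1/5}$, which proves (3). \qed

\subsection{Proof of Theorem \ref{thm:limit}}\label{sec:prooflimit}
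For $f=G$, $G^0$, $\xi_\pm$, $\xi_\pm^0$ or $D_\pm$, put $f^N(t)=N^{-1/2}f(N^2t)$. Define $Y^N_\pm$ and $Y^{0,N}_\pm$ from $\hat Y_\pm$ and $\hat Y^0_\pm$ in the same way. Let $\alpha^N_\pm(dt)=\sqrt N\,a_\pm(N^2t)\,dt$.

\step1 By Proposition \ref{prop:noise}, each of the pairs $(Y^N_+,Y^N_-)$ and $(Y^{0,N}_+,Y^{0,N}_-)$ converges in law to the pair \eqref{eq:Y}. Given any subsequence, we pass to a further one along which they converge jointly. By Skorokhod's theorem, we may realize the systems so that they converge almost surely, locally uniformly, to limits $Y_\pm$ and $Y^0_\pm$. By \eqref{eq:moments}, these limits are $O(t^{1/5})$ at $0$.

The polynomial error bounds of Sections \ref{sec:linear}--\ref{sec:tight} hold with probability tending to one. After a further extraction, they hold eventually, almost surely, for any countable set of parameters. Proposition \ref{prop:free} and \eqref{eq:K} then give the locally uniform convergence
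\begin{equation}\label{eq:freelimit}
G^{0,N}\to\gamma^0:=(1-K)^{-1}Y^0_++(1+K)^{-1}Y^0_-.
\end{equation}

\step2 Fix such a realization. By Proposition \ref{prop:limit}, every subsequence has a further one along which $G^N\to\gamma$ locally uniformly, where $\gamma$ comes from a solution driven by $Y_\pm$. By Theorem \ref{thm:unique}, there is only one solution. This proves existence and convergence.

\step3 By \eqref{eq:D}, $\gamma\ge\gamma^0$. The two terms of $\gamma^0$ are independent centered Gaussian processes, self-similar of index $1/4$. They do not vanish identically, because $Y^0_\pm$ do not. So $\gamma^0(1)$ has positive variance, and $\gamma(1)$ is unbounded. If $n\ge2$, then \eqref{eq:gas} forces $\gamma>0$ almost everywhere. Since $\gamma$ is self-similar, $\gamma(1)>0$ almost surely. \qed

\section{Coupling estimates}\label{sec:coupling}
\begin{Lem}\label{lem:stationary}
The following hold.
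\begin{enumerate}
\item $\zeta_j(s)\le\zeta^0_j(s)\prec1$.
\item Let $\e>0$. Almost surely, for large $t$, each $\zeta_j^0$ with $j\le t^2$ vanishes somewhere in every subinterval of $[0,2t]$ of length $t^\e$.
\item There is a sign $\sigma$ such that $\sigma(X^0(u)-X^0(s))\prec(1+s-u)^{1/4}$ for $u\le s$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $\varphi\in(0,1)$, consider a free half whose probe has inward rate $cr\varphi$. Its gaps $\hat\zeta$ are stationary under the product law with $\mathbb P(\hat\zeta_j\ge m)=\varphi^m$. With $\varphi=\max\{1-\rho,1/c\}$, the basic coupling gives $\zeta^0\le\hat\zeta$. This proves (1).

For (2), take an interval of length $\Lambda=\lfloor t^\e/2\rfloor$ with integer endpoints, and let $\Theta_i$ be the time in it during which $\hat\zeta_i\ge1$. The martingale decomposition of $\hat\zeta_i$ gives
\[
\Theta_{i+1}-2\Theta_i+\Theta_{i-1}=\Op(\sqrt\Lambda),\qquad i\ge2.
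\]
Let $L=\lceil\Lambda^{1/10}\rceil$. On $[j,j+2L)$, the function $\Theta$ is within $\Op(L^2\sqrt\Lambda)$ of an affine function. By stationarity, its averages over $[j,j+L)$ and $[j+L,j+2L)$ are $\varphi\Lambda+\Op(\Lambda/\sqrt L)$. Hence $\Theta_j=\varphi\Lambda+o(\Lambda)<\Lambda$.

For (3), take $\varphi=1/c$, so that the rates are those of the free half. Start the stationary probe $\hat X$ at $X(0)$, and couple the initial gaps so that they are ordered. Both probes perform every inward jump, and their outward jumps are ordered. So $X^0-\hat X$ is monotone in time. It remains to show $|\hat X(s)-\hat X(u)|\prec\sqrt L$, where now $L=\lceil\sqrt{1+s-u}\,\rceil$.

The sum $c^{-1}\sum_{n\le i<n+m}w_i\hat z_i$ has drift $\one\{\hat\zeta_m\ge1\}-\varphi$. Average it over $L\le m<2L$. The averaged drift is $\Op(L^{-1/2})$ and the martingale has rate $O(L)$, so the increment over $[u,s]$ is $\Op(L^{3/2})$. On the other hand, up to a constant, the average is $\hat X$ times a factor of order $L$, plus a combination of $2L$ independent gaps with coefficients $O(L)$. The increment of this combination is also $\Op(L^{3/2})$. Dividing by $L$ finishes the proof.
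\end{proof}

Part (1) shows that, in a free or non-free half,
\begin{equation}\label{eq:nondeg}
x-X(s)\prec H(x,s).
\end{equation}

\begin{Lem}\label{lem:inward}
In a free or non-free half, $X(u)-X(s)\prec\sqrt{1+s-u}$ for $u\le s$.
\end{Lem}

\begin{proof}
Let $x=\lfloor X(u)-t^\e\sqrt{1+s-u}\rfloor$. The function $H(\cdot,u)$ vanishes to the left of $X(u)$ and grows at most linearly. Hence $P_{s-u}H(\cdot,u)(x)=o(1)$. By \eqref{eq:duhamel} and \eqref{eq:moments}, $H(x,s)\prec(1+s-u)^{1/4}$. Now apply \eqref{eq:nondeg}.
\end{proof}

\begin{Lem}\label{lem:disc}
For $u\le s$, we have $\displaystyle D(s)-D(u)\prec1+\int_u^s\frac{a(v)\,dv}{\sqrt{1+s-v}}$.
\end{Lem}

\begin{proof}
Regard $\zeta^0-\zeta$ as a configuration of second class particles, whose total number is $D$. One is born in gap $1$ whenever an inward jump of the probe is suppressed. When a clock removes a hole from a gap with $\zeta_j=0<\zeta_j^0$, we move the oldest second class particle there. It dies when it leaves gap $1$ toward the probe.

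Given the past, the direction of each move is fair, except in gap $1$, where death has probability $cr/(1+cr)$. So we may assign in advance independent copies of this killed walk to the particles, in order of birth. The number $L_k$ of steps of the $k$th walk satisfies $\mathbb P(L_k\ge m)\le Cm^{-1/2}$. Binomial tail bounds give, simultaneously for all $k_1\le k_2\le t^2$ and $1\le m\le t^2$,
\[
\#\{k\in[k_1,k_2]:L_k\ge m\}\prec1+(k_2-k_1)m^{-1/2}.
\]
The births form a Poisson process run at speed $ra$. Thus the number of births in any interval $J$ is $\prec1+\int_Ja$.

The particles move at bounded rate, so they stay in the gaps $j\le t^2$. By Lemma \ref{lem:stationary}(2), each one moves at least once in every time interval of length $t^\e$. So a particle born at $v$ and alive at $s$ has $L_k\ge(s-v)t^{-\e}-1$. Finally, $D(s)-D(u)$ is at most the number of survivors born in $(u,s]$. Sum the last bounds over the $O(\log t)$ dyadic ranges of the age $s-v$.
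\end{proof}

\begin{Lem}\label{lem:trapped}
If $G\ge g\ge1$ on $(u,s)$, then
\begin{equation}\label{eq:mass}
\int_u^sa_\pm\prec1+\sqrt{s-u}+(s-u)/g,
\end{equation}
and \eqref{eq:Dup} holds.
\end{Lem}

\begin{proof}
If $n=1$, then $a_\pm=0$ on $(u,s)$. Let $n\ge2$, and consider a subinterval of length $\tau\ge1$. By Lemma \ref{lem:inward}, each probe moves inward by at most $\Op(\sqrt\tau)$ in it.

For $0<i<n$, look at the last time that $z_i$ touched $z_{i+1}$. This shows that the leftward displacement of $z_i$ is at most that of $z_{i+1}$, plus one, plus the oscillation of the random walk defined by the clocks of particle $i$. The same holds for rightward displacements and $z_{i-1}$. By induction, every trapped particle moves by $\Op(\sqrt\tau)$.

Suppose $\tau\le g^2t^{-\e}$ and $t$ is large. Then the largest of the $n$ gaps between the probes stays nonempty throughout the subinterval. The sum of the positions of the trapped particles to its right has drift $-a_+$; if there are none, $a_+=0$. Hence $\int a_+\prec\sqrt\tau$ over the subinterval, and similarly for $a_-$. Adding over subintervals gives \eqref{eq:mass}. When $g^2<t^\e$, we use $a_\pm\le1$ instead. Lemma \ref{lem:disc} and a dyadic sum then give \eqref{eq:Dup}.
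\end{proof}

\section{Linearization and the free halves}\label{sec:linear}
We work with one half and its own constant $A$. Let
\[
Q_\ell f(t)=\int_0^t\frac\ell\tau\,p_\tau(\ell)\,f(t-\tau)\,d\tau .
\]
The kernel is a probability density on $(0,\infty)$, and its mass beyond $h$ is $O(\ell/\sqrt h)$.

Write $\tau=t-s$ and $\chi=\bX(t)-\bX(s)$. Then $|\chi|\le|A|\min\{\sqrt\tau,\tau/\sqrt t\}$ and $K(t,s)=(\chi/\tau)p_\tau(\chi)$. Moreover,
\begin{equation}\label{eq:factor}
p_\tau(\chi-\ell)=p_\tau(\ell)\,e^{\chi\ell/2\tau-\chi^2/4\tau}=p_\tau(\chi)\,e^{\chi\ell/2\tau-\ell^2/4\tau}.
\end{equation}
Insert these two forms in the two terms of $2p'_\tau(\chi-\ell)=(\ell/\tau-\chi/\tau)p_\tau(\chi-\ell)$. For $\ell\le\sqrt t$, we obtain
\begin{equation}\label{eq:jump}
\int_0^t\Big|2p'_\tau(\chi-\ell)-\frac\ell\tau p_\tau(\ell)+K(t,s)\Big|\,ds\le\frac{C\ell}{\sqrt t}.
\end{equation}

Now differentiate \eqref{eq:Hbar} at $x=\bX(t)-\ell$, where $\bar H$ vanishes, and let $\ell\downarrow0$. This gives $\int_0^tK(t,s)ds=1-2\psi(A)\Phi_1(A)$. Every real $A$ arises for some $(\rho,c)$, and $K$ is odd in $A$. Also, $k(t,s)$ and $|K(t,s)|$ decrease in $t$. Therefore
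\begin{equation}\label{eq:K}
\theta:=\int_0^t|K(t,s)|\,ds<1,\qquad |Kf(t)-Kf(s)|\le C\sqrt{\frac{t-s}t}\,\sup_{[0,t]}|f| ,
\end{equation}
where $\theta$ does not depend on $t$. For the second bound, note that the $L^1$ distance between the two kernels is $2\int_s^t|K(t,v)|dv$.

\begin{Lem}\label{lem:linear}
In a free or non-free half, suppose that $\max\{1,\sup_{[0,t]}|\xi|\}\le d\le\ell/4$ and $\ell\le\sqrt t$. Then
\[
Q_\ell\xi(t)=\hat Y(t)+K\xi(t)+\kappa\int_0^tp_\tau(\chi-\ell)\,a(s)\,ds
+\Op\Big(\frac{d^2}\ell+\frac{d\ell}{\sqrt t}+\sqrt\ell+\frac d{\ell^2}\int_0^ta\Big).
\]
\end{Lem}

\begin{proof}
Apply \eqref{eq:main} at $x=\bX(t)-\ell$, where $H=\bar H=0$. For $|y|\le d$ and $j=1,2$,
\[
|p^{(j)}_\tau(\chi-\ell-y)|\le C(\tau+\ell^2)^{-(j+1)/2}.
\]
By Taylor's formula, the first integral in \eqref{eq:main} is $-\int_0^tp'_\tau(\chi-\ell)\xi(s)ds+O(d^2/\ell)$. Replacing $X$ by $\bX$ in the second integral costs $O(d\ell^{-2}\int_0^ta)$. By \eqref{eq:moments}, replacing $E(x,t)$ by $E(\bX(t),t)$ costs $\Op(\sqrt\ell)$. Multiply by $\kappa=2/b$ and use \eqref{eq:jump}.
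\end{proof}

\begin{Prop}\label{prop:free}
We have $\xi^0(t)=\hat Y^0(t)+K\xi^0(t)+\Op(t^{1/5})$, and \eqref{eq:freebounds} holds.
\end{Prop}

\begin{proof}
We drop the superscript $0$.

\step1 We first show $|\xi(t)|\prec t^{3/8}$. Let $R=t^{1/2+\e}$. For large $t$ and $s\le t$, Lemma \ref{lem:inward} gives $X(s)\ge-R$. Also $H(R,s)>0$ by \eqref{eq:main}, so $X(s)\le R$.

Let $U$ and $\bar U$ be the integrals of $H$ and $\bar H$ over $(-\infty,x]$, and put
\[
V(x,s)=b\int_0^s\big[\Phi_{s-v}(x-\bX(v))-\Phi_{s-v}(x-X(v))\big]dv .
\]
Integrate \eqref{eq:main} from $-2R$, where $V=o(1)$. For $|x|\le2R$ and $s\le t$, this gives
\[
|U-\bar U-V|\le\mathcal E:=t^{3/4+2\e}.
\]
The function $V$ is bounded and continuous, vanishes at $s=0$, and solves
\[
(\partial_s-\partial_x^2)V=b\big(\one\{x>\bX(s)\}-\one\{x>X(s)\}\big).
\]
Where the right side is positive, $U=0$, and so $V\le\mathcal E$. Where it is negative, $\bar U=0$, and so $V\ge-\mathcal E$. By the maximum principle, $|V|\le\mathcal E$ everywhere, and hence $|U-\bar U|\le2\mathcal E$.

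If $\xi(t)>0$, evaluate this at $X(t)$, where $U=0$ and $\bar U$ is at least a constant times $\xi(t)^2$. If $\xi(t)<0$, evaluate it at $\bX(t)$, where $\bar U=0$ and $\xi(t)^2\prec U$ by \eqref{eq:nondeg}. The claim follows.

\step2 Suppose $|\xi(t)|\prec d:=t^\beta$, where $1/4\le\beta\le3/8$. Put
\[
m=(\sqrt t/d)^{1/5},\qquad \ell=dm,\qquad h=d^2m^4=o(t).
\]
By Lemma \ref{lem:stationary}(3), $\sigma(\xi(u)-\xi(s))\prec h^{1/4}+h/\sqrt t$ whenever $t-h\le u\le s\le t+h$. Hence
\[
\sigma Q_\ell\xi(t)-\Op(\mathcal E')\le\sigma\xi(t)\le\sigma Q_\ell\xi(t+h)+\Op(\mathcal E'),\qquad
\mathcal E'=h^{1/4}+\frac h{\sqrt t}+\frac{d\ell}{\sqrt h}.
\]
Apply Lemma \ref{lem:linear} at times $t$ and $t+h$. By \eqref{eq:moments} and \eqref{eq:K}, the function $\hat Y+K\xi$ changes by $\Op(h^{1/4}+d\sqrt{h/t})$ between them. With our choices, every error is $\Op(d/m)$. Thus
\[
\xi(t)=\hat Y(t)+K\xi(t)+\Op\big(t^{(12\beta-1)/10}\big).
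\]
Since $\theta<1$ and $|\hat Y(t)|\prec t^{1/4}$, we may replace $\beta$ by $\max\{1/4,(12\beta-1)/10\}$.

\step3 Starting from $3/8$, the successive values of $\beta$ are $0.35$, $0.32$, $0.284$ and $1/4$. One more application of Step 2 gives the error $t^{1/5}$. The increment bound in \eqref{eq:freebounds} then follows from \eqref{eq:moments} and \eqref{eq:K}.
\end{proof}

\section{Pressure of the trapped particles}\label{sec:gas}
From now on $\rho=\rho_c$, and we use the rescaling of Section \ref{sec:prooflimit}. Macroscopic times lie in a fixed but arbitrary interval $[0,T]$, so that $\prec$ allows a factor $N^\e$. Put $S=D_++D_-$. By Theorem \ref{thm:phases}(2), \eqref{eq:freebounds} and \eqref{eq:onesided},
\begin{equation}\label{eq:apriori}
|\xi^N_\pm(t)|+G^N(t)+S^N(t)\prec t^{1/4}+N^{-1/2},\qquad
S^N(t)-S^N(s)\prec(t-s)^{1/4}+N^{-1/10}
\end{equation}
for $s\le t$.

\begin{Lem}\label{lem:total}
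We have $\alpha^N_\pm[0,T]\prec1$ and $|\alpha^N_+[0,t]-\alpha^N_-[0,t]|\prec N^{-1/2}$.
\end{Lem}

\begin{proof}
In microscopic variables, apply \eqref{eq:main} at time $2t$ and at $x=\bX(2t)-\sqrt t$. There $H=\bar H=0$ for large $t$. Both $E$ and the first integral are $\Op(t^{1/4})$, while $p_{2t-s}(x-X(s))\ge C^{-1}t^{-1/2}$ for $s\le t$. Hence $\int_0^ta_\pm\prec t^{3/4}$.

The sum $\sum_{0<i<n}z_i$ has drift $a_--a_+$. This sum and its martingale part are $\Op(\sqrt t)$, which gives the second bound.
\end{proof}

Divide microscopic time into windows $J$ of length $h=N^{6/5}$, with left endpoints $t_J$. Let $\omega_J$ be the sum of the oscillations of $X_+$ and $X_-$ on $J$. Call $J$ {\it good} if $\omega_J\le N^{0.45}$. We use the same letters for the rescaled windows, whose length is $|J|=N^{-4/5}$.

\begin{Lem}[Gas law]\label{lem:gas}
Fix $\vartheta>0$. Let $\mathcal J_\vartheta$ consist of the windows which are good, together with those on which $G^N\ge\vartheta$ throughout. Then
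\[
\sum_{J\in\mathcal J_\vartheta}\big|G^N(t_J)\,\alpha^N_+(J)-(n-1)|J|\big|\prec N^{-1/20}.
\]
The windows which are not good have total rescaled length $\prec N^{-1/20}$.
\end{Lem}

\begin{proof}
We use microscopic variables. Put $m^\pm_J=\int_Ja_\pm$. There are $O(N^{4/5})$ windows, and $\sum_Jm_J^\pm\prec N^{3/2}$ by Lemma \ref{lem:total}.

\step1 Since $a_\pm\le1$, Lemma \ref{lem:disc} shows that all upward increments of $D_\pm$ within $J$ are $\prec1+(m_J^\pm)^{1/2}$. The oscillation of $D_\pm$ on $J$ is at most twice the largest upward increment, plus the initial value, minus the final value. The last two terms telescope, and $D_\pm(0)=0\le D_\pm$. By the Cauchy--Schwarz inequality, the oscillations of $D_\pm$ therefore sum to $\Op(N^{1.15})$.

The oscillations of $\bX$ sum to $O(N)$. Those of $\xi_\pm^0$ sum to $\Op(N^{6/5})$, by \eqref{eq:freebounds}. Thus $\sum_J\omega_J\prec N^{6/5}$, and the number of windows which are not good is $\prec N^{3/4}$.

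\step2 Let $n\ge2$, let $J$ be good, and put $f(z)=(z-z_0(t_J))^2$. The sum $\sum_{0<i<n}f(z_i)$ has drift
\[
2(n-1)+a_-\nabla^-f(z_1)-a_+\nabla^+f(z_{n-1}).
\]
When $a_-=1$, we have $\nabla^-f(z_1)=O(N^{0.45})$. When $a_+=1$, we have $\nabla^+f(z_{n-1})=2G(t_J)+O(N^{0.45})$.

On $J$, the trapped particles are within $\Op(\sqrt N)$ of $z_0(t_J)$. So the sum is $\Op(N)$. Its martingale increment is $\Op(\sqrt{Nh})$, as one sees by stopping when that distance exceeds $N^{1/2+\e}$. Hence
\[
|G(t_J)m_J^+-(n-1)h|\prec N^{0.45}(m_J^++m_J^-)+N^{1.1}.
\]
This also holds for $n=1$, since then $m_J^+>0$ implies $G(t_J)\le\omega_J$. The sum over good windows is $\Op(N^{1.95})$.

\step3 If $G\ge\vartheta\sqrt N$ on $J$, then $m_J^+\prec N^{0.7}$ by \eqref{eq:mass}, and so $G(t_J)m_J^+\prec h$. Such windows which are not good contribute $\Op(N^{3/4}h)=\Op(N^{1.95})$. Divide by $N^2$ to finish.
\end{proof}

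\section{Tightness and limit points}\label{sec:tight}
We work with a fixed realization as in Section \ref{sec:prooflimit}. By symmetry, we may assume $A\ge0$, so that $K\ge0$. Put
\[
\lambda=h=N^{-0.03},\qquad t_0=N^{-0.01},\qquad
I^N(t)=\int_0^tk(t,s)\,e^{-\lambda^2/4(t-s)}\,\alpha^N_+(ds).
\]
Apply Lemma \ref{lem:linear} with $\ell=\lambda N$. By \eqref{eq:apriori} and Lemma \ref{lem:total}, the rescaled error is $\Op(N^{-1/2}\lambda^{-2}+\lambda/\sqrt{t_0}+\sqrt\lambda)$ on $[t_0,T]$. All the other terms are $\Op(1)$, and hence so is the integral against $\alpha_\pm^N$.

The kernel of that integral has supremum and total variation $O(\lambda^{-2})$ in $s$. So Lemma \ref{lem:total} lets us replace $\alpha^N_-$ by $\alpha^N_+$. By \eqref{eq:factor}, the kernel equals that of $I^N$ up to a factor $1+O(\lambda/\sqrt{t_0})$. Thus $I^N\prec1$ and, uniformly on $[t_0,T]$,
\begin{equation}\label{eq:L}
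Q_\lambda\xi^N_\pm=Y^N_\pm\pm K\xi^N_\pm+\kappa_\pm I^N+o(1).
\end{equation}
Subtracting the same equation for the free halves gives
\begin{equation}\label{eq:LD}
Q_\lambda D^N_\pm=Z^N_\pm\pm KD^N_\pm+\kappa_\pm I^N+o(1),\qquad Z^N_\pm=Y^N_\pm-Y^{0,N}_\pm .
\end{equation}
Since $\lambda/\sqrt h=N^{-0.015}$, the one-sided bound in \eqref{eq:apriori} gives, on $[t_0,T]$,
\begin{equation}\label{eq:sandwich}
Q_\lambda S^N(t+h)-o(1)\le S^N(t)\le Q_\lambda S^N(t)+o(1),\qquad \sup_{[t,t+h]}S^N\le S^N(t)+o(1).
\end{equation}
On $[0,t_0]$, both $S^N$ and $G^N$ are $o(1)$.

\begin{Lem}\label{lem:tight}
There is a finite random $C$ such that $\limsup_N\sup_{[0,t]}S^N\le Ct^{1/5}$ for $t\le T$. The masses $\alpha_+^N[0,T]$ are bounded, and
\begin{equation}\label{eq:modulus}
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\sup_{0\le t-s\le\delta}\big(S^N(t)-S^N(s)\big)=0 .
\end{equation}
\end{Lem}

\begin{proof}
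We drop the superscript $N$.

\step1 Fix $\vartheta>0$. We claim that if $t_0\le u\le t-h$ and $G\ge\vartheta$ on $(u,t]$, then
\begin{equation}\label{eq:Iup}
I(t)\le I(u+h)+C\sqrt{t-u}\,/\vartheta+o(1).
\end{equation}
For $s\le u$, we have $k(t,s)\le k(u+h,s)$ and $e^{-\lambda^2/4(u+h-s)}\ge1-\lambda^2/h$. So the mass before $u$ contributes at most $I(u+h)+o(1)$.

For the mass after $u$, bound the kernel by $C(t-s+\lambda^2)^{-1/2}$. This function is nearly constant on each window. By Lemma \ref{lem:gas}, the windows inside $(u,t]$ contribute at most $C\sqrt{t-u}/\vartheta+\Op(N^{-1/20}/\lambda)$. By \eqref{eq:mass}, the two incomplete windows contribute $\Op(N^{-4/5}/\lambda)$. This proves \eqref{eq:Iup}.

\step2 Fix a dyadic $t_*\le T$, and let $\vartheta=t_*^{1/4}$. On $[0,t_*]$, we have $|Z_+|+|Z_-|+|G^0|\le M+o(1)$ with $M=Ct_*^{1/5}$. For $t\in[t_0,t_*]$, let $u$ be the supremum of the times up to $t$ at which $G<\vartheta$. Then $u\ge t_0$ and $S(u)\le\vartheta+M+o(1)$. If $t\le u+h$, the same bound holds for $S(t)$.

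Otherwise, use $KD_+\ge0$ in \eqref{eq:LD}, and then \eqref{eq:sandwich}:
\[
\kappa_+I(u+h)\le Q_\lambda S(u+h)+M+o(1)\le\vartheta+2M+o(1).
\]
By \eqref{eq:Iup}, $I(t)\le C(M+t_*^{1/4})+o(1)$. Adding the two equations \eqref{eq:LD} and using $|D_+-D_-|\le S$, we get
\[
S(t)\le M+\theta\sup_{[0,t_*]}S+(\kappa_++\kappa_-)I(t)+o(1).
\]
As $\theta<1$, the first assertion follows. Now \eqref{eq:LD} shows that $I$ is bounded. Since $T$ is arbitrary, we may bound $\alpha_+[0,T]$ by a multiple of $I(T+1)$.

\step3 For \eqref{eq:modulus}, we may assume $t_0\le s\le t\le s+\delta$. Fix $\vartheta>0$. Let $u$ be the supremum of the times in $[s,t]$ at which $G<\vartheta$, with $u=s$ if there are none. Since $G(s)\ge0$,
\[
S(u)-S(s)\le\vartheta+|G^0(u)-G^0(s)|+o(1).
\]
If $t\le u+h$, then $S(t)-S(u)\le o(1)$. Otherwise, by \eqref{eq:sandwich}, \eqref{eq:LD} and \eqref{eq:Iup},
\[
S(t)-S(u)\le Q_\lambda S(t)-Q_\lambda S(u+h)+o(1)\le F(t)-F(u+h)+C\sqrt\delta/\vartheta+o(1),
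\]
where $F=Z_++Z_-+K(D_+-D_-)$. The functions $F$ and $G^0$ are asymptotically equicontinuous, by \eqref{eq:K}, \eqref{eq:freelimit} and Step 2. Let $N\to\infty$, then $\delta\downarrow0$, and then $\vartheta\downarrow0$.
\end{proof}

\begin{Prop}\label{prop:limit}
Every subsequence has a further one along which $G^N\to\xi_++\xi_-$ locally uniformly, where $(\xi_+,\xi_-,\alpha)$ is a solution driven by $Y_\pm$.
\end{Prop}

\begin{proof}
\step1 By Lemma \ref{lem:tight}, we may assume that $\xi^N_\pm=\xi_\pm^{0,N}+D^N_\pm$ converge weak-$*$ in $L^\infty_{\rm loc}$ to functions $\xi_\pm$, which are $O(t^{1/5})$ at $0$. We may also assume $\alpha^N_+\to\alpha$ vaguely.

Integrate \eqref{eq:L} against $\phi\in C_c(0,\infty)$. The operators $Q_\lambda$ form an approximate identity, and $K\xi_\pm^N\to K\xi_\pm$ pointwise and boundedly. Also, $\int\phi(t)k(t,s)e^{-\lambda^2/4(t-s)}dt$ converges uniformly in $s$ to a continuous function. This yields \eqref{eq:volterra}.

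\step2 The function $\gamma=\xi_++\xi_-\ge0$ is the weak limit of $G^N$. By \eqref{eq:modulus} and \eqref{eq:freelimit}, its upward increments are uniformly small over short intervals, outside a null set. So $\gamma$ has essential one-sided limits at each $u>0$, and $\gamma(u+)\le\gamma(u-)$. The functions $Y_\pm$ and $K\xi_\pm$ are continuous, so the same holds for $k\alpha$. It also holds for
\[
I_0(t)=\int_{[0,t)}p_{t-s}(0)\,\alpha(ds),
\]
because $I_0-k\alpha$ is continuous on $(0,\infty)$.

We now exclude downward jumps. For $u<t$, consider the probability density
\[
\mu(v)=\frac{\sqrt{t-u}}{\pi(t-v)\sqrt{u-v}},\qquad v<u .
\]
It satisfies $\int_s^u\mu(v)(v-s)^{-1/2}dv=(t-s)^{-1/2}$ for $s<u$. Hence $I_0(t)\ge\int_0^u\mu I_0$. As $t\downarrow u$, the density concentrates just to the left of $u$, and so $I_0(u+)\ge I_0(u-)$. Thus $k\alpha$, $\xi_\pm$ and $\gamma$ have continuous versions.

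\step3 By \eqref{eq:modulus}, up to errors which vanish as $N\to\infty$ and $\delta\downarrow0$, the value $G^N(t)$ lies between the averages of $G^N$ over $[t,t+\delta]$ and $[t-\delta,t]$. These averages converge uniformly to those of $\gamma$. Near $t=0$, we use the first bound of Lemma \ref{lem:tight}. Hence $G^N\to\gamma$ locally uniformly.

\step4 Let $\phi\in C_c[0,\infty)$. By Step 3, $\int\phi\gamma\,d\alpha=\lim_N\int\phi G^Nd\alpha^N_+$. By Lemma \ref{lem:gas}, the windows in $\mathcal J_\vartheta$ contribute $(n-1)\int\phi\,dt+o(1)$. On every other window, $G^N\le2\vartheta$ for large $N$, so these windows contribute $O(\vartheta)$. Letting $\vartheta\downarrow0$ gives \eqref{eq:gas}.
\end{proof}

\section{Convergence of the noise}\label{sec:noise}
\begin{Prop}\label{prop:noise}
Let $\rho=\rho_c$. Each of the pairs $(Y_+^N,Y_-^N)$ and $(Y^{0,N}_+,Y^{0,N}_-)$ converges in law, locally uniformly, to the independent processes \eqref{eq:Y}.
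\end{Prop}

\begin{proof}
Tightness follows from \eqref{eq:moments}. Let $\eta_s$ be the occupation variables of a half, in microscopic time.

\step1 Fix $\delta>0$, and consider the region $\delta N^2\le s\le TN^2$, $\bX(s)+\delta N\le y\le N/\delta$. Take the difference of \eqref{eq:main} between $y$ and $y+L$, where $L=\lfloor N^{1/10}\rfloor$. The increment of $E$ is $\Op(\sqrt L)$. Since $|\xi|\prec\sqrt N$ and $\int a\prec N^{3/2}$, both integrals have $y$-derivative $\Op(N^{-1/2})$. So the average of $\eta_s$ over $(y,y+L]$ is $\varrho(y,s)+o(1)$, uniformly in the region.

\step2 Let $\tau=\sqrt N$, and condition on the past $\mathcal F_{s-\tau}$. Outside an event of vanishing probability, the sites near $y$ evolve on $[s-\tau,s]$ as in the ordinary symmetric exclusion process. Put $g_v=P_v\eta_{s-\tau}$. By Step 1 and $L\ll\sqrt\tau$, both $g_\tau(y)$ and $g_\tau(y+1)$ equal $\varrho(y,s)+o(1)$.

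By duality \cite[Chapter VIII]{L} and Duhamel's formula, the conditional covariance of $\eta_s(y)$ and $\eta_s(y+1)$ in the ordinary process is
\[
-\int_0^\tau\mathbb E\Big[\one\{|R_v-R'_v|=1\}\big(g_{\tau-v}(R_v)-g_{\tau-v}(R'_v)\big)^2\Big]dv,
\]
where $(R,R')$ is the two-particle exclusion process started from $(y,y+1)$. The distance $|R-R'|$ is a reflected random walk, so the indicator has mean $O((1+v)^{-1/2})$. Also $|\nabla^+g_v|\le C(1+v)^{-1/2}$. The covariance is thus $O(\tau^{-1/2}\log\tau)$, and in probability
\[
\mathbb E\big[(\eta_s(y+1)-\eta_s(y))^2\,\big|\,\mathcal F_{s-\tau}\big]=2\varrho(1-\varrho)(y,s)+o(1).
\]
The differences between these squares and their conditional means are orthogonal at times more than $\tau$ apart. Hence, in macroscopic space-time averages over the region, the squares may be replaced by $2\varrho(1-\varrho)$.

\step3 The predictable quadratic variation of $m_y$ has rate $c^2(\eta(y+1)-\eta(y))^2$ for $y>X$, and rate zero for $y<X-1$. Fix finitely many times, and view the corresponding variables $N^{-1/2}M_0$ as terminal values of martingales. Their jumps are $O(N^{-1/2})$. By Step 2, their predictable covariations converge in probability to those of the stochastic integral in \eqref{eq:Y}, after multiplication by $\kappa c=2/\rho^*$. Indeed, the rates are bounded, so the omitted parts of space-time, and the neighborhoods of the singularities of the kernels, contribute $o(1)$ as $\delta\downarrow0$.

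The initial part of $E(x,t)$ is $c\sum_{y>0}(\eta_0(y)-\rho)\sum_{y'\ge y}q_t(y'-x)+O(1)$. It is a sum of independent variables, which we place before the dynamics in the filtration. The two halves have independent initial conditions and no common jumps. The martingale central limit theorem \cite[Chapter VIII]{JS} now gives the finite-dimensional distributions of \eqref{eq:Y}.
\end{proof}

\section{Uniqueness}\label{sec:unique}
\begin{Thm}\label{thm:unique}
For given $Y_\pm$, there is at most one solution in the sense of Definition \ref{def:sol}.
\end{Thm}

\begin{proof}
Consider two solutions, and mark their differences by a bar.

\step1 We have $\bar\gamma\,\bar\alpha=2(n-1)dt-\gamma_1\alpha_2-\gamma_2\alpha_1$. This measure is nonpositive when $n=1$. When $n\ge2$, both $\gamma_i$ are positive almost everywhere, and $\alpha_i\ge(n-1)\gamma_i^{-1}dt$. Since $\gamma_1/\gamma_2+\gamma_2/\gamma_1\ge2$, again $\bar\gamma\,\bar\alpha\le0$.

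\step2 By \eqref{eq:volterra}, $k\alpha_i=O(t^{1/5})$ near $0$, so $\alpha_i[0,t]=O(t^{7/10})$. Let $\nu$ be the image of $s^{-1/2}\bar\alpha(ds)$ under $s\mapsto\log s$. It has finite variation on each half-line $(-\infty,\tau]$. Let
\[
o_v(y)=p_{1-e^{-v}}(A-e^{-v/2}y).
\]
This is the transition density from $y$ to $A$ of the diffusion with generator $\partial_y^2-\frac y2\partial_y$. In logarithmic time, \eqref{eq:volterra} becomes
\[
\bar\xi_\pm=\pm\tilde K*\bar\xi_\pm+\kappa_\pm\tilde k*\nu,\qquad
\tilde k(v)=e^{-v/2}o_v(A),\qquad\tilde K(v)=2e^{-v/2}o_v'(A).
\]
Both kernels are supported on $(0,\infty)$ and integrable, and $\|\tilde K\|_1=\theta<1$. By the Neumann series, $\bar\gamma=R*\nu$ for some $R\in L^1(0,\infty)$, with Fourier transform
\[
\widehat R=\kappa_+\frac{\widehat k}{1-\widehat K}+\kappa_-\frac{\widehat k}{1+\widehat K}.
\]
Here $\widehat k$ and $\widehat K$ are the transforms of $\tilde k$ and $\tilde K$.

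\step3 We show $\operatorname{Re}\widehat R(\omega)>0$ for every real $\omega$. Put $z=\frac12+i\omega$ and $f(y)=\int_0^\infty e^{-zv}o_v(y)\,dv$. The functions $f$ and $f'$ are bounded at infinity, and $f''-\frac y2f'=zf$ for $y\ne A$. Moreover, $f(A)=\widehat k(\omega)$. The usual jump relation for the heat kernel, as in \eqref{eq:jump}, gives $2f'(A\pm)=\widehat K(\omega)\mp1\ne0$.

Multiply the differential equation by $\overline{f}e^{-y^2/4}$ and integrate on either side of $A$:
\[
\mp f'(A\pm)\,\overline{f(A)}\,e^{-A^2/4}=\int_{\pm(y-A)>0}\big(|f'|^2+z|f|^2\big)e^{-y^2/4}dy .
\]
The right side has positive real part. So does $\widehat k/(1\mp\widehat K)=f(A)/(\mp2f'(A\pm))$, and the claim follows.

\step4 Let $j_\e$ be an even mollifier, and suppose $\tau$ is not an atom of $\nu$. Put $\nu_\e=(\nu*j_\e)\one_{(-\infty,\tau]}$. Since $R$ is supported on $(0,\infty)$, Plancherel's theorem gives
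\[
\int_{-\infty}^\tau(\bar\gamma*j_\e)(\nu*j_\e)=\int(R*\nu_\e)\,\nu_\e=\frac1{2\pi}\int\operatorname{Re}\widehat R\;|\widehat\nu_\e|^2\,d\omega .
\]
As $\bar\gamma$ is bounded and continuous on each half-line, the left side converges to $\int_{(-\infty,\tau]}\bar\gamma\,d\nu$. This is nonpositive by Step 1. By Step 3 and Fatou's lemma, the Fourier transform of $\nu\one_{(-\infty,\tau]}$ vanishes. Hence $\bar\alpha=0$. Finally, $\theta<1$ gives $\bar\xi_\pm=0$.
\end{proof}

\end{document}
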